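\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Rate and stability of type I blow up]{Rate and stability of type I blow up for the energy critical wave equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arbitrary finite energy solutions of the focusing energy critical wave equation in dimensions $N=3,4,5$. We prove that the energy norm of a solution which blows up at time $T$ is $O((T-t)^{-N/2})$, which is the rate of the ODE blow up. In every backward light cone the ODE bound holds up to a power of $|\log(T-t)|$. We also bound the norm at any time by its values at one earlier and one later time, so that every blow up is either of type I or of type II. Finally, the blow up time is continuous at every type I solution. Hence any blow up on the boundary of the scattering set is of type II.
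\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real valued solutions of
\begin{equation}\label{eq:nlw}
\Box u=|u|^{p-1}u,\qquad \Box=\partial_t^2-\Delta,\qquad p=\frac{N+2}{N-2},
\end{equation}
on $\R^{N+1}$, where $N\in\{3,4,5\}$. The main example is the quintic equation on $\R^{3+1}$. No symmetry is assumed. We write $u[t]=(u(t),u_t(t))$ and $\partial u=\nabla_{t,x}u$, and $\|\cdot\|$ is the norm of $\calH=\dot H^1\times L^2$. Data in $\calH$ determine a maximal solution $u[\cdot]\in C([0,T_+);\calH)$ with $u\in L^p_{\rm loc}([0,T_+);L^{2p})$. The time $T_+$ is lower semicontinuous in the data, and $u[t]$ depends continuously on the data for $t<T_+$; see \cite{KM}.

The simplest singular solution of \eqref{eq:nlw} is the ODE solution
\begin{equation}\label{eq:ode}
u(t,x)=c_N(T-t)^{-\gamma},\qquad \gamma=\frac{N-2}{2},
\end{equation}
for which $|\partial u|^2$ is a multiple of $(T-t)^{-N}$. A finite energy solution with $T_+<\infty$ is said to be of \emph{type I} if $\|u[t]\|\to\infty$ as $t\to T_+$, and of \emph{type II} if $\|u[t]\|$ stays bounded. Since the conserved energy is indefinite, there could also be a third, mixed type, whose norm makes larger and larger excursions and keeps returning to a bounded set.

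Type II solutions were constructed in \cite{KST,KS} for $N=3$ and in \cite{HR,J} for $N=4,5$. Krieger and Nahas \cite{KN} proved that the solutions of \cite{KST,KS} with small radiation are limits of scattering solutions. In particular $T_+$ is discontinuous at their data. A general description of the threshold near the ground state is given in \cite{KNS}. The picture expected in \cite{DKM,KN}, and supported by the numerical work \cite{BCT}, is that the transition between scattering and blow up takes place through solutions of bounded norm, while type I blow up is stable and is governed by \eqref{eq:ode}.

For radial solutions in dimension three, Duyckaerts, Kenig and Merle \cite{DKM} excluded the mixed type and described all type II solutions. Without symmetry, the large data results on soliton resolution \cite{DJKM,CHS} take boundedness in $\calH$ as a hypothesis. To our knowledge, the published results on type I blow up for \eqref{eq:nlw} concern special solutions and their perturbations. In particular, the stability of ODE blow up is proved in \cite{DS,D,O,KL}.

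Our main result applies to all finite energy solutions.

\begin{thm}\label{thm:main}
There are positive constants $C,q,\eps_1$, depending only on $N$, such that every solution of \eqref{eq:nlw} has the following properties.

\smallskip
\noindent{\rm (a)} For $0\le t_0\le t\le t_1<T_+$,
\begin{equation}\label{eq:twotime}
\|u[t]\|\le C\big(1+\|u[t_0]\|+\|u[t_1]\|\big)^q.
\end{equation}
In particular, if $T_+<\infty$ then $u$ is of type I or of type II.

\smallskip
\noindent{\rm (b)} Let $0<T\le T_+$ be finite, and choose $R>0$ with
\[
\int_{|x|>R}\big(|\partial u(0)|^2+|u(0)|^{p+1}\big)\,dx\le\eps_1 .
\]
Then for $T/2\le t<T$ and all $x_0\in\R^N$,
\begin{align}
\|u[t]\|^2&\le C\big(1+\|u[0]\|\big)^q+C\Big(\frac{R+T}{T-t}\Big)^N,\label{eq:global}\\
\int_{|x-x_0|<T-t}|\partial u(t)|^2\,dx&\le C\Big(\|u[0]\|+\log\frac{T}{T-t}\Big)^q.\label{eq:local}
\end{align}

\smallskip
\noindent{\rm (c)} If $u$ is of type I, then $T_+:\calH\to(0,\infty]$ is continuous at $u[0]$. Thus all data near $u[0]$ lead to finite time blow up. Consequently, a solution whose data lie in the closure of the set of forward global data, for instance on the boundary of the scattering set, is global or of type II.
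\end{thm}

By (c), the instability found in \cite{KN} cannot occur at any type I solution. By (a), the decomposition into solitons along a sequence of times proved in \cite{DJKM} applies to every blow up solution whose norm does not tend to infinity.

\begin{rem}\label{rem:sharp}
The rate in \eqref{eq:global} is attained for the quintic equation. Let $U''=U^5$, $U(0)=0$, $U'(0)=1$, and let $T$ be the blow up time of $U$. Take the data $(0,\chi)$, where $\chi\in C_c^\infty(\R^3)$, $0\le\chi\le1$, and $\chi=1$ for $|x|\le T+1$. Positivity of the fundamental solution gives $0\le u\le U$, and $u=U$ for $|x|\le 1$. Hence $T_+=T$ and $\|u[t]\|^2\gtrsim(T-t)^{-3}$.
\end{rem}

\begin{rem}
In (c) one cannot add that the nearby solutions are of type I. Place the solution of Remark~\ref{rem:sharp} far away from a compactly supported type II solution with the same blow up time. The sum is of type I. An arbitrarily small rescaling of the first piece delays its blow up and produces a type II solution.
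\end{rem}

\begin{rem}
For \eqref{eq:ode} the left side of \eqref{eq:local} is constant in time. We do not know whether the logarithm can be removed, nor whether every type I solution has an ODE profile. The exponent $q$ given by the proof is large.
\end{rem}

Part (b) is an energy critical counterpart of the theorems of Merle and Zaag \cite{MZ1,MZ2}, who obtained the ODE rate for $p\le1+\frac4{N-1}$ from the Lyapunov functional of \cite{AM}. Between this exponent and the energy critical one, Killip, Stovall and Vi\c{s}an \cite{KSV} bounded a time average of the integral in \eqref{eq:local} by $(T-t)^{-1}$. Hamza and Zaag \cite{HZ} improved this by logarithmic factors, and Kaabi \cite{Ka} recently obtained the ODE rate under a hypothesis on the profile. These three works treat general non-characteristic points of the blow up surface, whereas we stay below the first blow up time. The use of uniform a priori bounds to prove continuity of the blow up time is familiar from subcritical parabolic equations \cite{Q}.

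The proof has three steps. In Section~\ref{sec:average} we localize Levine's combination of the energy and virial identities \cite{L}. We use a weight which varies only across nearly flat spacelike surfaces, far outside the light cone. The flux terms can then be absorbed, and we obtain bounds on time averages of the local norm.

The main difficulty is to pass from time averages to a fixed time. In a critical problem, many bubbles or waves could concentrate at very small scales and for a very short time, without affecting the average. In Section~\ref{sec:morawetz} we exploit the fact that the solution exists both before and after the time in question. The flux through null planes shows that no single small ball carries much more than the average. The positivity of this flux is the classical null energy condition; null planes were used for defocusing equations in \cite{WY}. We then prove a Morawetz estimate in the exterior of a double light cone, in which the nonlinear term cancels exactly. It controls a sum over all dyadic annuli around a given point. Other Morawetz estimates with weights homogeneous in space-time appear in \cite{Na,DJKM}.

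In Section~\ref{sec:fixed} we deduce that the balls which carry at least half of the average cluster around a bounded number of points. An induction on the size of the average then gives a polynomial bound at a fixed time. Theorem~\ref{thm:main} follows in Section~\ref{sec:proof}.

\section{Bounding time averages near the blow up time}\label{sec:average}

All implicit constants depend only on $N$. We put $e=|\partial u|^2+|u|^{p+1}$ and
\[
\calN(t,x,r)=\int_{B(x,r)}\Big(|\partial u(t)|^2+\frac{u(t)^2}{r^2}\Big),\qquad
m(t,x,r)=\frac1r\int_{t-r}^{t+r}\calN(t',x,r)\,dt' .
\]
These quantities are invariant under the scaling $u\mapsto\lambda^\gamma u(\lambda t,\lambda x)$ of \eqref{eq:nlw}. We first record the local form of the small data theory.

\begin{lem}\label{lem:small}
There are $\eps_0,\eps_1>0$ such that the following holds for a solution on an interval $I$ and for $t,t_1\in I$.

{\rm (i)} If $\calN(t_1,x,r)\le\eps_0$ and $|t-t_1|\le r/2$, then
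\[
\calN(t,x,r/2)+\|u(t)\|^2_{L^{p+1}(B(x,r/2))}\lesssim\calN(t_1,x,r).
\]
The smallness hypothesis holds if $\int_{B(x,r)}e(t_1)\le\eps_1$.

{\rm (ii)} If $\int_{|x|>R}e(t_1)\le\eps_1$, then $\int_{|x|>2R+|t-t_1|}|\partial u(t)|^2\lesssim1$.
\end{lem}

\begin{proof}
In case (i), extend the restriction of $u[t_1]$ to $B(x,r)$ to data of squared norm $\lesssim\calN(t_1,x,r)$. In case (ii), multiply $u[t_1]$ by a cutoff which vanishes for $|x|\le R$ and equals $1$ for $|x|\ge2R$. In both cases the new data are small. They generate a global solution whose norm is bounded by a multiple of theirs \cite{KM}. It agrees with $u$ on the stated region by finite speed of propagation. The inequalities of Sobolev and H\"older give the claims.
\end{proof}

Suppose that $m(t,x,r)\le\eps_0/2$. Then $\calN(t_1,x,r)\le2m(t,x,r)$ for some $t_1$ with $|t_1-t|\le r/4$. Therefore
\begin{equation}\label{eq:epsreg}
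\calN(t',x,r/2)+\|u(t')\|^2_{L^{p+1}(B(x,r/2))}\lesssim m(t,x,r)\qquad\text{for }|t'-t|\le r/4 .
\end{equation}

Next, let $X=a\partial_t+b\cdot\nabla$ be a vector field and $\psi$ a function, both Lipschitz and compactly supported in $(0,T_+)\times\R^N$. Write $\dv X=a_t+\nabla\cdot b$. Multiplication of \eqref{eq:nlw} by $Xu-\psi u$ gives
\begin{equation}\label{eq:identity}
\iint\calQ[X,\psi]\,dx\,dt=0,
\end{equation}
where
\begin{equation}\label{eq:Q}
\begin{split}
\calQ[X,\psi]={}&-a_tu_t^2+u_t(\nabla a-b_t)\cdot\nabla u+\sum_{i,j}\partial_ib_j\,\partial_iu\,\partial_ju\\
&+\Big(\psi+\frac{\dv X}2\Big)(u_t^2-|\nabla u|^2)+\Big(\psi+\frac{\dv X}{p+1}\Big)|u|^{p+1}\\
&+u(\psi_tu_t-\nabla\psi\cdot\nabla u).
\end{split}
\end{equation}
The integrations by parts are justified by mollification, since $|u|^p\in L^1_tL^2_x$ locally in time. If $b=0$ and the supports reach $t=0$, the right side of \eqref{eq:identity} is replaced by
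\begin{equation}\label{eq:bdry}
\int_{t=0}\Big[a\Big(\frac{|\partial u|^2}2-\frac{|u|^{p+1}}{p+1}\Big)-\psi uu_t\Big]\,dx .
\end{equation}
For a cutoff function $\chi$ we have
\begin{equation}\label{eq:cutoff}
\calQ[\chi X,\chi\psi]=\chi\,\calQ[X,\psi]+O\big(|\partial\chi|\,(|X|\,e+|\psi|\,|u|\,|\partial u|)\big).
\end{equation}

\begin{prop}\label{prop:average}
Let $u$ be a solution on $[0,T)$, let $0<\tau\le T/2$, and let $A\subset\R^N$ be compact and nonempty. Put
\[
\varrho(x)=16\tau+\dist(x,A),\qquad
\Omega=\Big\{(t,x):t\ge0,\ \frac{\varrho(x)}{40}\le T-t\le\frac{\varrho(x)}{10}\Big\}.
\]
If $x_1,\dots,x_n\in A$ have mutual distances at least $\tau/64$, then
\[
\sum_{i=1}^nm\Big(T-\tau,x_i,\frac\tau2\Big)\lesssim n+\int e(0)\,dx+\frac{|\{\varrho\le40T\}|}{T^N}+\iint_\Omega\min\Big\{\frac{u^2}{\varrho^3},\frac1{\varrho^{N+1}}\Big\}.
\]
\end{prop}

\begin{proof}
Fix a Lipschitz function $\zeta\ge0$ which is positive exactly on $(\frac1{40},\frac1{10})$ and satisfies $\int\zeta^N=1$. With $\sigma=(T-t)/\varrho(x)$, set
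\[
a=\int_0^\sigma\zeta^N,\qquad b=0,\qquad \mu=-a_t=\frac{\zeta(\sigma)^N}{\varrho},\qquad\psi=\frac\mu3 .
\]
These functions are Lipschitz and compactly supported in $[0,T)\times\R^N$. Also $0\le a\le1$, and $\mu$ is supported in $\Omega$. Since $|\nabla\varrho|\le1$, we have $|\nabla a|\le\mu/10$ and $|\partial\mu|\lesssim\zeta^{N-1}\varrho^{-2}$. Formula \eqref{eq:Q} reads
\[
\calQ=\mu\Big[\frac56u_t^2+\frac16|\nabla u|^2+\Big(\frac13-\frac1{p+1}\Big)|u|^{p+1}\Big]+u_t\nabla a\cdot\nabla u+\frac u3(\mu_tu_t-\nabla\mu\cdot\nabla u).
\]
As $\frac1{p+1}\le\frac3{10}$, the Cauchy--Schwarz inequality gives
\[
\calQ\ge2c\,\mu e-C\zeta^{N-2}\varrho^{-3}u^2
\]
for some $c>0$. We have $\zeta^{N-2}u^2=(\zeta^N|u|^{p+1})^{(N-2)/N}$. By Young's inequality the negative term is therefore at most $c\,\mu|u|^{p+1}+C\varrho^{-N-1}$ in size. It is also $\lesssim\varrho^{-3}u^2$, and it vanishes outside $\Omega$. Hence
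\[
\calQ\ge c\,\mu e-C\,\mathbf 1_\Omega\min\{\varrho^{-3}u^2,\varrho^{-N-1}\}.
\]

At $t=0$ the function $\psi$ is $O(T^{-1})$ and is supported in $\{\varrho\le40T\}$. Moreover $T^{-1}|uu_t|\lesssim e+T^{-N}$. Thus \eqref{eq:bdry} is $\lesssim\int e(0)+T^{-N}|\{\varrho\le40T\}|$. It follows that $\iint\mu e$ is bounded by the right side of the asserted inequality.

Finally, the cylinders $\{|t-(T-\tau)|<\tau/2,\ |x-x_i|<\tau/2\}$ have bounded overlap. On them $\frac1{34}\le\sigma\le\frac3{32}$, so $\mu\gtrsim\tau^{-1}$. Since $\tau^{-2}u^2\lesssim|u|^{p+1}+\tau^{-N}$, the left side is $\lesssim n+\iint\mu e$.
\end{proof}

\section{Null planes and a Morawetz estimate outside the light cone}\label{sec:morawetz}

In this section $u$ is a solution on $[-1,1]$, and all cylinders are centered at time zero. We write
\[
Q(x,r)=(-r,r)\times B(x,r),\qquad m(x,r)=m(0,x,r),\qquad\Lambda=m(0,1).
\]

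\begin{lem}\label{lem:null}
We have
\begin{gather}
\iint_{Q(0,3/4)}|u|^{p+1}\lesssim\Lambda,\label{eq:pot}\\
m(x,r)\lesssim\Lambda\qquad\text{for }|x|\le1/4,\ 0<r\le1/4.\label{eq:morrey}
\end{gather}
\end{lem}

\begin{proof}
For \eqref{eq:pot}, use \eqref{eq:identity} with $X=0$ and with a cutoff $\psi\ge0$ which equals $1$ on $Q(0,3/4)$ and is supported in $Q(0,1)$.

For \eqref{eq:morrey}, let $\omega$ be a unit vector, let $H(s)=\max\{-2,\min\{s,2\}\}$, and define at the point $(t,x')$
\[
X=H\Big(\frac{\omega\cdot(x'-x)-t}r\Big)\,(\partial_t+\omega\cdot\nabla).
\]
This field is bounded and divergence free, and \eqref{eq:Q} gives
\[
\calQ[X,0]=r^{-1}H'\,(u_t+\omega\cdot\nabla u)^2 .
\]
Here $H'\ge0$, and $H'=1$ on $Q(x,r)$. Insert a cutoff which equals $1$ on $Q(0,1/2)$ and is supported in $Q(0,3/4)$. By \eqref{eq:cutoff} and \eqref{eq:pot} the error is $O(\Lambda)$. Summing over the $2N$ signed coordinate vectors $\omega$, we obtain
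\[
\iint_{Q(x,r)}|\partial u|^2\lesssim\Lambda r .
\]
By Poincar\'e's inequality, the mean values of $u$ over $Q(x,\rho)$ and $Q(x,\rho')$ differ by $O(\Lambda^{1/2}\rho^{-\gamma})$ whenever $\rho/2\le\rho'\le\rho\le1/4$. The mean over $Q(x,1/4)$ is $O(\Lambda^{1/2})$. Since $\gamma>0$, summation over dyadic scales shows that the mean over $Q(x,r)$ is $O(\Lambda^{1/2}r^{-\gamma})$. One more application of Poincar\'e's inequality gives $r^{-3}\iint_{Q(x,r)}u^2\lesssim\Lambda$.
\end{proof}

This lemma treats one scale at a time. The next one controls a sum over all scales.

\begin{lem}\label{lem:morawetz}
Let $s\in\R^N$, $|s|\le1/4$. Put $r=|x-s|$, and $v=(r^2-t^2)^{\gamma/2}u$ for $|t|<r$. Then
\begin{equation}\label{eq:morawetz}
\iint_{|t|<r<1/8}\Big(1-\frac{t^2}{r^2}\Big)^{3/2}|\partial v|^2\,\frac{dx\,dt}{r^{N-1}}\lesssim\Lambda .
\end{equation}
\end{lem}

\begin{proof}
Let $z=t/r$, $y=1-z^2$ and $h(z)=(1-z^2)_+^{(N-1)/2}$. We use the multiplier
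\[
X=\Big(zh(z)-2N\int_0^zh\Big)\partial_t+h(z)\,\partial_r,\qquad\psi=\frac{\gamma h(z)}r .
\]
Both $X$ and $\psi$ are locally Lipschitz away from the vertex $(0,s)$, and $X$ is bounded. In each of the two regions $\pm t>r$, the field $X$ is constant and $\psi=0$. Thus $\calQ=0$ there.

\smallskip
\emph{The quadratic form.} For $|z|<1$ we have $h'=-(N-1)zh/y$ and $\dv X=-Nh/r$. Hence
\[
\psi+\frac{\dv X}{p+1}=0,\qquad\psi+\frac{\dv X}2=-\frac hr ,
\]
so the nonlinear term in \eqref{eq:Q} cancels. What remains is
\[
\calQ=\calA(\partial u)-W\cdot\partial(u^2),\qquad W=\tfrac12(-\psi_t,\nabla\psi).
\]
Here the dot is the Euclidean product on $\R^{N+1}$, and
\begin{align*}
\calA(\partial u)=\frac h{ry}\Big[&(N-1)(2-z^2)u_t^2+z(3N-2-Nz^2)u_tu_r\\
&+\big(1+(N-2)z^2\big)u_r^2+2y\big(|\nabla u|^2-u_r^2\big)\Big].
\end{align*}
For $N=3,4,5$,
\begin{multline*}
4(N-1)(2-z^2)\big(1+(N-2)z^2\big)-z^2(3N-2-Nz^2)^2\\
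=y^2\big(8(N-1)-N^2z^2\big)\ge7y^2 .
\end{multline*}
Therefore
\begin{equation}\label{eq:coercive}
\calA(\eta)\gtrsim\frac{hy}r\,|\eta|^2\qquad\text{for all }\eta\in\R^{N+1}.
\end{equation}

\smallskip
\emph{The lower order term.} We remove it by a ground state substitution, as in the usual proof of Hardy's inequality. Let $w=(r^2-t^2)^{-\gamma/2}$ and $\xi=\partial w/w$. Let $V$ be the image of $\xi$ under the symmetric matrix of $\calA$. In $(t,r)$ components,
\begin{gather*}
\xi=\frac\gamma{ry}(z,-1),\qquad V=\frac{\gamma h}{2r^2y}\big((N-2)z,\ Nz^2-2\big),\\
W=\frac{\gamma h}{2r^2y}\big((N-1)z,\ Nz^2-1\big).
\end{gather*}
Consequently
\[
Y:=W-V=\frac{\gamma h}{2r^3y}\,(t,x-s),\qquad \dv Y=\frac{\gamma^2h}{r^3y}=V\cdot\xi=\calA(\xi).
\]
Since $\calA(\partial u-u\xi)=\calA(\partial u)-V\cdot\partial(u^2)+\calA(\xi)u^2$ and $\partial u-u\xi=w\,\partial v$, we arrive at
\begin{equation}\label{eq:square}
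\calQ=\calA(w\,\partial v)-\dv(u^2Y).
\end{equation}
Extend $Y$ and $\calA$ by zero to $|t|\ge r$. Away from the vertex, $Y$ is then the position vector $(t,x-s)$ times a locally bounded function which is homogeneous of degree $-3$. By Euler's identity its distributional divergence has no singular part on the light cone. So \eqref{eq:square} holds in distributions away from the vertex.

\smallskip
\emph{Integration.} For small $\delta>0$ choose $\chi\ge0$ supported in $Q(s,1/4)\setminus Q(s,\delta)$ and equal to $1$ on $Q(s,1/8)\setminus Q(s,2\delta)$. We may take $|\partial\chi|\lesssim\delta^{-1}$ on $Q(s,2\delta)$ and $|\partial\chi|\lesssim1$ elsewhere. Now use \eqref{eq:identity}, \eqref{eq:cutoff} and \eqref{eq:square}. We have $|\psi|\lesssim r^{-1}$ and $|Y|\lesssim r^{-2}$, and both vanish for $r<|t|$. Hence
\[
\iint\chi\,\calA(w\,\partial v)\lesssim\iint_{Q(s,1/4)}(e+u^2)+\frac1\delta\iint_{Q(s,2\delta)}\Big(e+\frac{u^2}{\delta^2}\Big).
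\]
The first term is $O(\Lambda)$ by \eqref{eq:pot}. The second is $\lesssim m(s,4\delta)\lesssim\Lambda$, by \eqref{eq:pot} rescaled to $Q(s,4\delta)$ and by \eqref{eq:morrey}. Let $\delta\to0$. Since $hyw^2/r=y^{3/2}r^{1-N}$, the bound \eqref{eq:coercive} gives \eqref{eq:morawetz}.
\end{proof}

For $j\ge4$, let $D_j(s)$ be the part of the integral \eqref{eq:morawetz} over $2^{-j-2}<r<2^{-j+1}$. Then
\begin{equation}\label{eq:sumD}
\sum_{j\ge4}D_j(s)\lesssim\Lambda .
\end{equation}
The integrand in \eqref{eq:morawetz} vanishes when $u$ is a multiple of $w$. In fact
\begin{equation}\label{eq:boxw}
\Box w=\gamma(\gamma+1)w^p ,
\end{equation}
so one such multiple solves \eqref{eq:nlw} outside the cone. We deal with this degeneracy by using the equation and the fact that $w$ is unbounded near the cone.

\begin{lem}\label{lem:annulus}
Let $|s|\le1/4$ and $j\ge4$, and let $\ell=|x-s|\in(2^{-j-1},2^{-j}]$. Then
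\[
m(x,\ell/4)\lesssim\min\big\{1+D_j(s),\ (1+\Lambda)D_j(s)\big\}.
\]
\end{lem}

\begin{proof}
Write $D=D_j(s)$ and $m_*=m(x,\ell/4)$. We know that $D\lesssim\Lambda$ and $m(s,2\ell)\lesssim\Lambda$. Rescale so that $\ell=1$, keeping the number $\Lambda$ unchanged. On $Q_*=Q(x,1/4)$ we have $3/4<r<5/4$ and $|t|<r/3$. Let $c$ be the mean value of $v$ over $Q_*$. Poincar\'e's inequality gives
\begin{equation}\label{eq:close}
\|u-cw\|^2_{H^1(Q_*)}\lesssim D,\qquad\text{and so}\qquad m_*\lesssim c^2+D .
\end{equation}

\emph{(i) The bound $m_*\lesssim1+D$.} By \eqref{eq:close}, H\"older's inequality, and \eqref{eq:pot} rescaled to $Q_*$,
\[
m_*\lesssim D+\iint_{Q(x,1/8)}u^2\lesssim D+m_*^{2/(p+1)} .
\]
Since $2/(p+1)<1$, the claim follows.

\smallskip
\emph{(ii) The bound $m_*\lesssim(\Lambda D)^{1/2}$.} Let $0<\eta\le1/2$, $x'\in B(x,1/4)$, $r=|x'-s|$ and $t_\eta=(1-\eta)r$. For $|t|<1/4$, the integral of $y^{-3/2}$ over the time interval from $t$ to $t_\eta$ is $O(\eta^{-1/2})$. Hence
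\[
|v(t,x')-v(t_\eta,x')|^2\lesssim\eta^{-1/2}\int_{-r}^ry^{3/2}v_t^2\,dt' .
\]
Since $\gamma\ge1/2$, we also have
\[
v(t_\eta,x')^2\lesssim\eta^\gamma u(t_\eta,x')^2\lesssim\eta^{1/2}\int_{-2}^2(u^2+u_t^2)\,dt' .
\]
Integration over $Q_*$ gives $c^2\lesssim\eta^{-1/2}D+\eta^{1/2}\Lambda$. Take $\eta$ to be a small multiple of $D/\Lambda$, or let $\eta\to0$ if $D=0$. The claim follows from \eqref{eq:close}.

\smallskip
\emph{(iii) The bound $m_*\lesssim D$ for small $m_*$.} Suppose that $m_*\le\eps_0/2$. Fix a nonzero smooth bump function $\varphi\ge0$ supported in $Q(x,1/16)$. By the equation and \eqref{eq:epsreg},
\[
\Big|\iint u\,\Box\varphi\Big|\le\iint|u|^p\varphi\lesssim m_*^{p/2}.
\]
On the other hand $\iint w\,\Box\varphi\gtrsim1$ by \eqref{eq:boxw}. Thus \eqref{eq:close} gives $|c|\lesssim D^{1/2}+m_*^{p/2}$, and then $m_*\lesssim D+m_*^p$. So there is $\eps_2>0$, depending only on $N$, such that $m_*\le\eps_2$ implies $m_*\lesssim D$.

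\smallskip
If $m_*>\eps_2$, then (ii) gives $m_*\lesssim m_*^2\lesssim\Lambda D$. Together with (iii) this proves $m_*\lesssim(1+\Lambda)D$.
\end{proof}

\section{Passing from time averages to a fixed time}\label{sec:fixed}

The following estimate is the main ingredient of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:key}
There is $q_0\ge2$, depending only on $N$, such that every solution on $[t-r,t+r]$ satisfies, for all $x\in\R^N$,
\[
\int_{B(x,r/32)}|\partial u(t)|^2\lesssim m(t,x,r)+m(t,x,r)^{q_0}.
\]
\end{prop}

\begin{proof}
By translation and scaling we take $t=0$, $x=0$, $r=1$, and we use the notation of Section~\ref{sec:morawetz}. Let $B=B(0,1/32)$. For $L>0$ define
\[
G(L)=\sup\Big\{\frac1{m(0,1)}\int_B|\partial u(0)|^2\Big\}\in[0,\infty],
\]
where the supremum is over all solutions on $[-1,1]$ with $0<m(0,1)\le L$. The function $G$ is nondecreasing, and $G(\eps_0/2)<\infty$ by \eqref{eq:epsreg}. We must show that $G$ grows at most polynomially.

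Fix a solution with $\Lambda=m(0,1)>0$. Call a pair $(x,r)\in B\times(0,1/4]$ \emph{heavy} if $m(x,r)>\Lambda/2$. The set $\{u[t]:|t|\le1\}$ is compact in $\calH$, so $\sup_xm(x,r)\to0$ as $r\to0$. Hence the radii of heavy pairs have a positive lower bound.

\smallskip
\emph{Step 1. There is a nonempty set $S\subset B$ with $\#S\lesssim1$ such that $\dist(x,S)\le32r$ for every heavy pair $(x,r)$.}

We select heavy pairs $(s_1,r_1),(s_2,r_2),\dots$ for as long as possible. At each stage the candidates are the heavy pairs $(x,r)$ with $|x-s_i|>32r$ for all previously selected $s_i$. We choose a candidate whose radius is at most twice the infimum of the radii of the candidates. If $i<k$, then $r_i\le2r_k$ and $|s_i-s_k|>32r_k$. Thus, in either order,
\[
r_k\le|s_i-s_k|/16\qquad\text{for }i\ne k .
\]

Let $i\neq k$ and $\ell=|s_i-s_k|\in(2^{-j-1},2^{-j}]$. Then $j\ge4$. Apply \eqref{eq:morrey} rescaled to $Q(s_k,\ell/4)$, and then Lemma~\ref{lem:annulus}. This gives
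\[
\Lambda\lesssim m(s_k,r_k)\lesssim m(s_k,\ell/4)\lesssim\min\big\{1+D_j(s_i),(1+\Lambda)D_j(s_i)\big\}.
\]
It follows that $D_j(s_i)\gtrsim\Lambda$. Indeed, use the first bound when $\Lambda$ exceeds a large constant, and the second bound otherwise. By \eqref{eq:sumD} there is an integer $k_1$, depending only on $N$, with the following property. For each $i$, the distances from $s_i$ to the other selected points lie in at most $k_1$ of the intervals $(2^{-j-1},2^{-j}]$.

This bounds the number of selected points. There is $C_0=C_0(N)>1$ such that each finite set $P\subset\R^N$ has a subset with at least $\#P/C_0$ points and with diameter at most $\diam P/8$. Suppose that more than $C_0^{k_1}$ points have been selected. Then we find nested sets $P_0\supset\dots\supset P_{k_1}$ of selected points, each with at least two elements, such that $\diam P_{l+1}\le\diam P_l/8$. Fix $s\in P_{k_1}$. Each $P_l$ contains a point whose distance to $s$ lies between $\diam P_l/2$ and $\diam P_l$. These $k_1+1$ distances lie in different dyadic intervals, which is a contradiction.

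So the selection stops after at most $C_0^{k_1}$ stages. Let $S$ consist of the selected points and the origin. Since no candidates remain, $S$ has the required property.

\smallskip
\emph{Step 2. Covering by balls which are not heavy.}

For $x\in B\setminus S$ let $\rho(x)=\dist(x,S)/64$. By Step 1 we have $m(x,\rho(x))\le\Lambda/2$. By Vitali's lemma there are points $x_i\in B\setminus S$ such that the balls $B(x_i,\rho(x_i)/32)$ cover $B\setminus S$ and the balls $B(x_i,\rho(x_i)/160)$ are disjoint. Put $m_i=m(x_i,\rho(x_i))$.

Assign to each $i$ a point $s\in S$ nearest to $x_i$, and the integer $j\ge4$ with $|x_i-s|\in(2^{-j-1},2^{-j}]$. By disjointness, each pair $(s,j)$ is assigned to $O(1)$ indices. Lemma~\ref{lem:annulus} gives
\[
m_i\lesssim m(x_i,|x_i-s|/4)\lesssim\min\big\{1+D_j(s),(1+\Lambda)D_j(s)\big\}.
\]
In particular there is $K=K(N)\ge1$ such that $m_i>K$ implies $m_i\lesssim D_j(s)$. From \eqref{eq:sumD} and $\#S\lesssim1$ we get
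\begin{equation}\label{eq:sums}
\sum_{m_i>K}m_i\lesssim\Lambda,\qquad\sum_im_i\lesssim\Lambda(1+\Lambda).
\end{equation}

\smallskip
\emph{Step 3. The recursion.}

Apply the definition of $G$, rescaled to each cylinder $Q(x_i,\rho(x_i))$. Since $m_i\le\Lambda/2$, the bounds \eqref{eq:sums} give
\[
\int_B|\partial u(0)|^2\le\sum_{m_i>0}G(m_i)\,m_i\lesssim\Lambda\,G(\Lambda/2)+\Lambda(1+\Lambda)\,G(\min\{K,\Lambda/2\}).
\]
Divide by $\Lambda$ and take the supremum over solutions with $\Lambda\le L$. We find
\[
G(L)\le C_1G(L/2)+C_1(1+L)\,G(\min\{K,L/2\})\qquad\text{for all }L>0 .
\]
Starting from $G(\eps_0/2)<\infty$, this shows that $G$ is finite everywhere. For $L\ge2K$ it becomes $G(L)\le C_1G(L/2)+C_2L$. Choose $q_0\ge2$ with $2^{q_0-1}\ge2C_1$. Induction over dyadic values of $L$ then gives $G(L)\lesssim1+L^{q_0-1}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

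We use Proposition~\ref{prop:key} in the following form. Let $u$ be a solution on $[0,T)$, and let $0<\tau\le T/2$. Let $F\subset\R^N$ be bounded, and let $\{x_i\}$ be a maximal subset of $F$ with mutual distances at least $\tau/64$. We call such a subset a \emph{net} in $F$. The balls $B(x_i,\tau/64)$ cover $F$, so
\begin{equation}\label{eq:net}
\int_F|\partial u(T-\tau)|^2\lesssim\sum_i(m_i+m_i^{q_0}),\qquad m_i=m(T-\tau,x_i,\tau/2).
\end{equation}

\medskip
\emph{Proof of {\rm(a)}.} By time translation and reversal, we may assume that $t_0=0$, $t_1=T$ and $t=T-\tau$ with $0<\tau\le T/2$. Put
\[
M=1+\int e(0)\,dx+\int e(T)\,dx .
\]

Call a ball \emph{charged} if the integral of $e(T)$ over it exceeds $\eps_1$. The radii of charged balls have a positive lower bound. Select disjoint charged balls for as long as possible. At each stage, choose one whose radius is at most twice the infimum among the charged balls disjoint from the previous ones. The selection stops after at most $M/\eps_1$ stages. Let $S$ consist of the centers and the origin, so that $\#S\lesssim M$, and put $d(x)=\dist(x,S)$.

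Every charged ball $B(x,r)$ meets a selected ball, and the first one it meets has radius at most $2r$. Hence $d(x)\le3r$. Therefore $B(x,d(x)/4)$ is not charged for any $x\notin S$.

Choose a Whitney covering of $\R^N\setminus S$ by balls $B(y_k,d_k/8)$, where $d_k=d(y_k)$, such that the balls $B(y_k,d_k/4)$ have bounded overlap. Put $\calN_k=\calN(T,y_k,d_k/4)$. Hardy's inequality, applied at each point of $S$, gives
\[
\sum_k\calN_k\lesssim\int\Big(|\partial u(T)|^2+\frac{u(T)^2}{d^2}\Big)\,dx\lesssim M^2 .
\]
By Lemma~\ref{lem:small}, $\calN(t',y_k,d_k/8)\lesssim\calN_k$ for $t'\in[0,T]$ with $T-t'\le d_k/8$. On $B(y_k,d_k/8)$ we have $d/10\le d_k/8$. Summation over $k$ gives
\begin{equation}\label{eq:outside}
\int_{d\ge10\tau}|\partial u(T-\tau)|^2\,dx+\int_0^T\!\!\int_{d\ge10(T-t')}\frac{u^2}{d^3}\,dx\,dt'\lesssim M^2 .
\end{equation}

It remains to treat the set $A=\{d\le16\tau\}$. We apply Proposition~\ref{prop:average} to $A$ and to a net in $A$, which has $O(M)$ points. Here $\varrho=\max\{16\tau,d\}$, so $|\{\varrho\le40T\}|\lesssim MT^N$. On the part of $\Omega$ where $d\le16\tau$, the integral of $\varrho^{-N-1}$ is $O(M)$. On the rest of $\Omega$ we have $\varrho=d$, and the integral of $u^2\varrho^{-3}$ is $O(M^2)$ by \eqref{eq:outside}. Thus $\sum_im_i\lesssim M^2$. By \eqref{eq:net} and \eqref{eq:outside},
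\[
\|u[T-\tau]\|^2\lesssim M^{2q_0}.
\]
Sobolev's inequality gives $M\lesssim(1+\|u[0]\|+\|u[T]\|)^{p+1}$, and \eqref{eq:twotime} follows.

If $T_+<\infty$ and $u$ is not of type I, then $\|u[t_n]\|$ is bounded along some sequence $t_n\to T_+$. Applying \eqref{eq:twotime} on $[0,t_n]$ shows that $u$ is of type II.

\medskip
\emph{Proof of {\rm(b)}.} Let $\tau=T-t$ and $M_0=\int e(0)\,dx$. In Proposition~\ref{prop:average} we now use the bound
\begin{equation}\label{eq:J}
\iint_\Omega\varrho^{-N-1}\lesssim\int_{\varrho\le40T}\varrho^{-N}\,dx .
\end{equation}
If $A$ is a single point, the right side is $O(\log(T/\tau))$. Hence
\[
m(T-\tau,x,\tau/2)\lesssim M_0+\log(T/\tau)\qquad\text{for all }x\in\R^N .
\]
A net in $B(x_0,\tau)$ has $O(1)$ points, so \eqref{eq:net} proves \eqref{eq:local} for $q$ large enough.

To obtain \eqref{eq:global} without a logarithm, we show that few of the $m_i$ can be large. By Lemma~\ref{lem:small}(ii) it suffices to consider $F=B(0,2R+T)$. Put $n_*=((R+T)/\tau)^N$. A net in $F$ has $O(n_*)$ points, and we order them so that $m_1\ge m_2\ge\cdots$. For each $n$, apply Proposition~\ref{prop:average} with $A=\{x_1,\dots,x_n\}$. Then $\varrho\ge16\tau$, and
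\[
|\{\varrho\le\lambda\}|\lesssim\min\{n\lambda^N,(R+T)^N\}\qquad\text{for }\lambda\le80T .
\]
So the right side of \eqref{eq:J} is
\[
\lesssim\sum_{j\ge0}\min\{n,2^{-jN}n_*\}\lesssim n\Big(1+\log_+\frac{n_*}n\Big).
\]
Since $nm_n\le m_1+\dots+m_n$, the proposition yields
\[
m_n\lesssim\frac{M_0}n+1+\log_+\frac{n_*}n .
\]
Insert this in \eqref{eq:net}. As $q_0\ge2$, we obtain
\[
\int_F|\partial u(t)|^2\lesssim M_0^{q_0}\sum_{n\ge1}n^{-q_0}+\sum_{n\lesssim n_*}\Big(1+\log_+\frac{n_*}n\Big)^{q_0}\lesssim M_0^{q_0}+n_* .
\]
This proves \eqref{eq:global}.

\medskip
\emph{Proof of {\rm(c)}.} Let $u$ be of type I with blow up time $T_*$, and let $u_n[0]\to u[0]$ in $\calH$. By lower semicontinuity, $\liminf T_+(u_n)\ge T_*$. Suppose that $T_+(u_n)$ does not converge to $T_*$. Then, along a subsequence, $T_+(u_n)\ge T$ for some fixed $T\in(T_*,3T_*/2)$.

The data converge in $\calH$, so one radius $R$ satisfies the hypothesis of (b) for all $n$. By \eqref{eq:global}, the norms $\|u_n[t]\|$ are bounded uniformly in $n$ and in $t\in[3T_*/4,T_*)$. For each such $t$ we have $u_n[t]\to u[t]$. Hence $\|u[t]\|$ stays bounded as $t\to T_*$, which is a contradiction.

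Thus $T_+$ is continuous at $u[0]$, and it is finite on a neighborhood of $u[0]$. In particular type I data do not belong to the closure of the set of forward global data. By (a), a blow up solution with data in this closure is of type II. \qed

\end{document}
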